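\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}

\newcommand{\DM}{\mathrm{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Lk}{\mathrm{Lk}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Residual finiteness growth in nonpositive curvature]{Arbitrarily large residual finiteness growth in nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{residual finiteness growth, depth function, CAT(0) groups, profinite topology.}
\subjclass{20E26, 20F65, 20F10}

\begin{abstract}
For every computable function $f$ we construct a compact, three-dimensional, nonpositively curved complex whose fundamental group is residually finite and has residual finiteness growth at least $f$. The main tool imposes relations on all finite quotients of a CAT(0) group without imposing them on the group itself. We also use it to show that residual finiteness is a $\Pi_2$-complete property of CAT(0) groups.
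\end{abstract}
\maketitle

Fix a residually finite group $G$ and a finite generating set $S$. A finite quotient of $G$ \emph{detects} the elements that have nontrivial image in it. We write $\DM_{G,S}(n)$ for the least $N$ such that each nontrivial element of length at most $n$ is detected by some quotient of order at most $N$. This function is the \emph{residual finiteness growth}, or \emph{depth function}, introduced in \cite{B10}. Bou-Rabee and Seward \cite{BS16} proved that it can exceed any prescribed function, and that it is computable when $G$ is finitely presented. Bradford \cite{Br24} approximately realized a wide range of fast growing functions. Kharlampovich, Myasnikov and Sapir \cite{KMS17} showed that finitely presented solvable groups can exceed any computable function.

These examples are far from nonpositive curvature. The groups of \cite{BS16} have finite subgroups of unbounded order, and those of \cite{KMS17} are solvable but not virtually abelian, so neither kind embeds in a CAT(0) group \cite[II.2.8, II.7.8]{BH99}. The familiar residually finite CAT(0) groups, such as virtually special groups and uniform arithmetic lattices, are linear, and so their residual finiteness growth is polynomially bounded \cite{BM15}. Our main result says that no such bound follows from the geometry. By a \emph{nonpositively curved complex} we mean a finite, connected, piecewise Euclidean complex that is locally CAT(0).

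\begin{thm}\label{Main}
For every computable function $f:\N\to\N$ there is a nonpositively curved complex of dimension three whose fundamental group $G_f$ is residually finite and has a finite generating set $S$ with $\DM_{G_f,S}(n)\geq f(n)$ for all $n\geq 1$.
\end{thm}

By the computability result of \cite{BS16}, the class of functions cannot be enlarged, except by functions lying below computable ones. The groups $G_f$ are torsion-free and have quadratic Dehn function and solvable conjugacy problem \cite[III.$\Gamma$.1]{BH99}. We know of no earlier result of this kind even for groups with polynomially bounded Dehn function. Our complexes contain flats and are not cube complexes, and we leave open whether Theorem \ref{Main} holds for cubulated groups or for hyperbolic groups. A hyperbolic group that is not residually finite was found only recently \cite{O26}.

Theorem \ref{Main} follows from a general transfer principle. Call a group \emph{cubical of dimension $d$} if it is the fundamental group of a compact, connected, nonpositively curved cube complex of dimension $d$.

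\begin{thm}\label{Transfer}
Let $Q$ be a finitely presented perfect group, and let $H\leq Q$ be cubical of dimension $d$. There is a nonpositively curved complex of dimension $\max(3,d+1)$ whose fundamental group $G$ contains $H$ and has the following properties.
\begin{enumerate}
\item[\rm (a)] For every homomorphism $\pi$ from $G$ to a finite group $\Phi$, there is a homomorphism $\theta$ from $Q$ onto a group of order at most $|\Phi|$ with $H\cap\ker\theta\leq H\cap\ker\pi$.
\item[\rm (b)] For every homomorphism $\theta$ from $Q$ to a finite group, there is a homomorphism $\pi$ from $G$ to a finite group with $H\cap\ker\pi=H\cap\ker\theta$.
\item[\rm (c)] $G$ is residually finite if and only if every nontrivial element of $H$ is detected by a finite quotient of $Q$.
\end{enumerate}
\end{thm}

Thus $G$ and $Q$ induce the same profinite topology on $H$. The group $Q$ need not be residually finite.

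The geometric content lies in the next theorem, which provides a nonpositively curved substitute for HNN extensions. Let $\Lambda$ be a group, let $E_1,\dots,E_k$ be nontrivial finitely generated free groups with $k\geq1$, and let $\alpha_i,\beta_i:E_i\to\Lambda$ be injective homomorphisms. A finite-index normal subgroup $N$ of $\Lambda$ is \emph{balanced} if $\alpha_i^{-1}(N)=\beta_i^{-1}(N)$ for every $i$.

\begin{thm}\label{Gluing}
If $\Lambda$ is cubical of dimension $d$, then there is a nonpositively curved complex of dimension $\max(3,d)$ whose fundamental group $G$ contains $\Lambda$ and has the following properties.
\begin{enumerate}
\item[\rm (a)] For every homomorphism $\pi$ from $G$ to a finite group and every $i$, the homomorphisms $\pi\circ\alpha_i$ and $\pi\circ\beta_i$ are conjugate.
\item[\rm (b)] The balanced subgroups are exactly the intersections of $\Lambda$ with the finite-index normal subgroups of $G$.
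\item[\rm (c)] $G$ is residually finite if and only if the balanced subgroups have trivial intersection.
\end{enumerate}
\end{thm}

The images of $\alpha_i$ and $\beta_i$ are not assumed to be convex, isometric to each other, or separable. For example, let $\Lambda=\langle z\rangle$ be infinite cyclic, and let $\alpha_1$ and $\beta_1$ send a generator of $E_1=\Z$ to $z^2$ and $z^3$. The corresponding HNN extension is the Baumslag--Solitar group $\mathrm{BS}(2,3)$, which is neither CAT(0) nor residually finite. The group $G$ is both, and $z^2$ is conjugate to $z^3$ in each of its finite quotients.

We apply Theorem \ref{Transfer} to cyclic subgroups of a single group.

\begin{prop}\label{Slow}
There is a finitely presented perfect group $Q$ with the following property. From an algorithm for a nondecreasing function $h:\N\to\N\cup\{0\}$, one can compute an element $a\in Q$ of infinite order such that:
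\begin{enumerate}
\item[\rm (i)] for every $m$, the element $a^{2^{h(m)}}$ is trivial in all quotients of $Q$ of order at most $m$;
\item[\rm (ii)] if $h$ is unbounded, then every nontrivial power of $a$ is detected by a finite quotient of $Q$.
\end{enumerate}
\end{prop}

Bridson and Wilton \cite{BW15} showed that one cannot decide whether a nonpositively curved square complex has a nontrivial connected finite cover. Since our construction also proves that groups \emph{are} residually finite, it gives the exact complexity of recognizing that property.

\begin{cor}\label{Complete}
Deciding whether the fundamental group of a three-dimensional nonpositively curved complex is residually finite is a $\Pi_2$-complete problem. In particular, it remains undecidable given an oracle for the halting problem.
\end{cor}

\section{Acknowledgements}

Several ideas used below are borrowed. The failure of separability in irreducible lattices in products of trees was discovered by Wise \cite{W07} and by Burger and Mozes \cite{BuM00}, who used it to destroy residual finiteness. Balanced subgroups come from the classical criteria for residual finiteness of HNN extensions \cite{BT78}. Attaching blocks with large angles along non-convex maps is in the spirit of Gromov's relative hyperbolization \cite{G87}. The way we make relators generate a normal subgroup in the proof of Theorem \ref{Transfer} is related to the Rips construction \cite{R82}. Counter machines with recorded histories were used to control finite quotients in \cite{KMS17}, and recording the history of a computation goes back to Bennett \cite{Be73}.

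\section{Proof of Theorem \ref{Main}}

\begin{proof}
We may assume that $f$ is strictly increasing. Put
$$h(m)=\min\{k\geq0 : m\leq f(2^{k+1})\}.$$
This function is computable, nondecreasing and unbounded. Let $a\in Q$ be given by Proposition \ref{Slow}, and apply Theorem \ref{Transfer} to $H=\langle a\rangle$, which is cubical of dimension one. We obtain a three-dimensional nonpositively curved complex. Its fundamental group $G_f$ is residually finite by Proposition \ref{Slow}(ii) and Theorem \ref{Transfer}(c). Let $S$ be a finite generating set of $G_f$ containing $a$.

Given $n\geq1$, choose $k$ with $2^k\leq n<2^{k+1}$. The element $a^{2^k}$ is nontrivial and has length at most $n$. Since $h(f(n))\leq k$, it is trivial in every quotient of $Q$ of order at most $f(n)$. By Theorem \ref{Transfer}(a), it is then trivial in every quotient of $G_f$ of order at most $f(n)$. Hence $\DM_{G_f,S}(n)>f(n)$.
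\end{proof}

\section{Proof of Theorem \ref{Transfer}}

\begin{proof}
We apply Theorem \ref{Gluing} with two pairs of homomorphisms. The first makes the relators of $Q$ generate a normal subgroup in the relevant finite quotients of a free group, and so produces finite quotients of $Q$. The second ties $H$ to those quotients.

Write $Q=\langle S\mid r_1,\dots,r_l\rangle$ with $S$ finite and nonempty. Let $F$ be the free group on $S$, and let $\psi:F\to Q$ be the natural map. Choose $w_1,\dots,w_t\in F$ whose images generate $H$. Consider the following finitely generated subgroups of $F$:
$$A=\langle r_1,\dots,r_l\rangle,\qquad E_1=\langle A,\ s^{-1}As\ (s\in S)\rangle,\qquad E_2=\langle A,w_1,\dots,w_t\rangle.$$
Then $\psi(E_1)=1$ and $\psi(E_2)=H$.

As $Q$ is perfect, $A$ surjects onto the abelianization of $F$. So there is a homomorphism $\phi:F\to A$ with $\phi(s)\equiv s$ modulo $[F,F]$ for all $s\in S$. Put $F_0=F$, and let $F_{c+1}$ be the subgroup generated by the squares of elements of $F_c$. These subgroups are fully invariant and have trivial intersection, and each $F/F_c$ is a finite $2$-group. The endomorphism of $F/F_c$ induced by $\phi$ is the identity on the Frattini quotient, so it is an automorphism. Therefore
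\begin{equation}\label{phi}
\phi^{-1}(F_c)=F_c\quad\text{for all }c,
\end{equation}
and in particular $\phi$ is injective.

The group $\Lambda=F\times H$ is cubical of dimension $d+1$. Define injective homomorphisms $\alpha_i,\beta_i:E_i\to\Lambda$ by
$$\alpha_1(x)=(x,1),\quad\beta_1(x)=(\phi(x),1),\quad\alpha_2(x)=(x,1),\quad\beta_2(x)=(x,\psi(x)).$$
Let $G$ be the group given by Theorem \ref{Gluing}. We regard $F$ and $H$ as subgroups of $\Lambda\leq G$.

To prove (a), let $\pi:G\to\Phi$ with $\Phi$ finite. By Theorem \ref{Gluing}(a),
$$|\pi(E_1)|=|\pi(\phi(E_1))|\leq|\pi(A)|.$$
Since $A\leq E_1$, we get $\pi(E_1)=\pi(A)$. Thus each $\pi(s)$ conjugates the finite group $\pi(A)$ into itself, and $\pi(A)$ is normal in $\pi(F)$. The group $\pi(F)/\pi(A)$ has order at most $|\Phi|$ and satisfies the relations of $Q$. Let $\theta:Q\to\pi(F)/\pi(A)$ be the resulting surjection. Suppose that $g\in H\cap\ker\theta$, and choose $x\in E_2$ with $\psi(x)=g$. Then $\pi(x)\in\pi(A)$. Multiplying $x$ by an element of $A$, which does not change $\psi(x)$, we may assume that $\pi(x)=1$. By Theorem \ref{Gluing}(a), the map $\pi$ also kills $\beta_2(x)=(x,g)$. Hence it kills $g$.

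To prove (b), let $\theta:Q\to\Psi$ with $\Psi$ finite. For $c\geq0$, let $N_{c,\theta}$ be the kernel of
$$\Lambda\to(F/F_c)\times\Psi\times\Psi,\qquad(x,g)\mapsto(xF_c,\theta(\psi(x)),\theta(g)).$$
Because $\psi$ kills $E_1$ and $\phi(E_1)$, equation \eqref{phi} shows that the preimages of $N_{c,\theta}$ under $\alpha_1$ and $\beta_1$ both equal $E_1\cap F_c$. Its preimages under $\alpha_2$ and $\beta_2$ both equal $E_2\cap F_c\cap\ker(\theta\circ\psi)$. So $N_{c,\theta}$ is balanced. It meets $H$ in $H\cap\ker\theta$, and (b) follows from Theorem \ref{Gluing}(b).

If every nontrivial element of $H$ is detected by a finite quotient of $Q$, then the subgroups $N_{c,\theta}$ have trivial intersection, and $G$ is residually finite by Theorem \ref{Gluing}(c). The converse follows from (a). This proves (c).
\end{proof}

\section{Proof of Theorem \ref{Gluing}}

\begin{proof}
An HNN extension is formed by attaching a cylinder $\Theta\times[0,1]$, where $\Theta$ is a graph, along its two ends. We replace the cylinder by a block $Z$ containing two copies of $\Theta$. The fundamental groups of these copies become conjugate in every finite quotient of $\pi_1(Z)$. On the other hand, the edges of each copy meet at angles of at least $3\pi/2$, which leaves room to attach them along paths that are far from geodesic. We prove residual finiteness by embedding the resulting group in a larger one, in which the conjugacy really holds and which is an amalgam along retracts.

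\medskip
\noindent\emph{Step 1: a subgroup that is not separable.}
Let $T$ and $T'$ be the Bruhat--Tits trees of $\PGL_2(\Q_5)$ and $\PGL_2(\Q_{13})$. The Hamilton quaternions give a torsion-free lattice $\Gamma$ in $\PGL_2(\Q_5)\times\PGL_2(\Q_{13})$ that projects injectively to each factor and acts simply transitively on the vertices of $T\times T'$; see \cite{M95} and \cite[Section 2.4]{BuM00}. The group $\Gamma$ is finitely generated and linear, hence residually finite, and it acts faithfully on $T'$. The quotient $C=\Gamma\backslash(T\times T')$ is a nonpositively curved square complex with one vertex and fundamental group $\Gamma$.

Fix a vertex $(\xi,\xi')$ of $T\times T'$, and let $K_0\leq\Gamma$ be the stabilizer of $\xi'$. It acts transitively on the vertices of $T$, so it is infinite. Let $N$ be a finite-index normal subgroup of $\Gamma$. We claim that $N\cap K_0$ moves some neighbor of $\xi'$. Otherwise, by normality and transitivity, the stabilizer in $N$ of each vertex of $T'$ would fix all neighbors of that vertex. The nontrivial group $N\cap K_0$ would then fix all of $T'$, contradicting faithfulness.

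The vertex $\xi'$ has finitely many neighbors, and the subgroups $N$ are closed under finite intersections. So there are distinct neighbors $b,b'$ of $\xi'$ such that every $N\cap K_0$ contains an element taking $b'$ to $b$. Let $K$ be the stabilizer of $b$ in $K_0$, and fix $\gamma\in K_0$ with $\gamma b'=b$. Then
\begin{equation}\label{dense}
\gamma\notin K,\quad\text{but}\quad\gamma\in KN\text{ for every finite-index normal subgroup $N$ of $\Gamma$.}
\end{equation}

Put $Y=K\backslash(T\times\{\xi'\})$. This is a finite connected graph, and the natural map $j:Y\to C$ is a local isometry taking edges to edges. Let $y_0,y_1\in Y$ be the images of $(\xi,\xi')$ and $(\gamma\xi,\xi')$. They are distinct because $\gamma\notin K$. The map $j$ identifies $\pi_1(Y,y_0)$ with $K$, and there is an edge path $\omega$ from $y_0$ to $y_1$ such that the loop $j\circ\omega$ represents $\gamma$.

\medskip
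\noindent\emph{Step 2: the attaching maps.}
Write $\Lambda=\pi_1(X)$, where $X$ is a compact nonpositively curved cube complex of dimension $d$ with a base vertex. Subdivide $X$ so that each edge is cut into four, and rescale so that the new edges have length one. Every element of $\Lambda$ is now represented by a based edge loop without backtracking whose length is divisible by four.

The constructions in this step and the next are made separately for each $i$, and we drop $i$ from the notation. For each element $e$ of a basis of $E$, wedge two new unit squares onto $X$, each by a corner at the base vertex. This changes neither $\pi_1(X)$ nor the curvature condition, and we keep the name $X$. Represent $\alpha(e)$ by a loop that runs one or more times around the first square, then follows a loop as above, and then runs once around the second square. Represent $\beta(e)$ in the same way. By choosing the numbers of turns we can give these two loops the same length.

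We obtain a subdivided rose $\Theta$ with base vertex $o$ and $\pi_1(\Theta,o)=E$, together with maps $\bar\alpha,\bar\beta:\Theta\to X$ inducing $\alpha,\beta$. Both maps are locally injective and send edges isometrically to edges. No edge of $\Theta$ is a loop.

\medskip
\noindent\emph{Step 3: the block.}
We use $\eta$ for oriented edges of $\Theta$, and $\bar\eta$ for the reverse of $\eta$. Take a copy $C_\eta$ of $C$ for each $\eta$, and let $j_\eta:Y\to C_\eta$ be the corresponding copy of $j$. For a vertex $v$ of $\Theta$, let $W_v$ be the wedge of the complexes $C_\eta$ over all $\eta$ starting at $v$, and let $w_v$ be its single vertex. Give
$$Z_v=W_v\times Y$$
the product metric multiplied by $1/\sqrt2$. For $\eta$ starting at $v$, the diagonal map
$$\delta_\eta:Y\to Z_v,\qquad\delta_\eta(y)=(j_\eta(y),y),$$
is an injective local isometry. Form $Z$ from the disjoint union of the spaces $Z_v$ by attaching one copy of $Y\times[0,1]$ for each edge $\{\eta,\bar\eta\}$, using $\delta_\eta$ at one end and $\delta_{\bar\eta}$ at the other. Attaching tubes along local isometries preserves nonpositive curvature \cite[II.11.13]{BH99}. So $Z$ is a nonpositively curved complex of dimension three. (All our gluings become cellular after barycentric subdivision.)

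If $y$ is a vertex of $Y$, then $\delta_\eta(y)=(w_v,y)$ for every $\eta$ starting at $v$. Hence the segments $\{y\}\times[0,1]$ form an embedded copy $\Theta_y$ of $\Theta$ in $Z$. Let $\zeta_\eta$ be the direction of the edge $\eta$ of $\Theta_y$ at its initial point $(w_v,y)$. We claim that
\begin{equation}\label{angle}
d(\zeta_\eta,\zeta_{\eta'})\geq3\pi/2\quad\text{in }\Lk((w_v,y),Z)
\end{equation}
whenever $\eta\neq\eta'$ both start at $v$, where $d$ is the path metric.

The link of $(w_v,y)$ in $Z_v$ is the spherical join $\Lk(w_v,W_v)*\Lk(y,Y)$. The set $\Sigma_\eta$ of directions of $\delta_\eta(Y)$ consists of midpoints of arcs of the join that run from $\Lk(w_v,C_\eta)$ to $\Lk(y,Y)$. For $\eta\neq\eta'$, the links of $w_v$ in $C_\eta$ and $C_{\eta'}$ lie in different components of $\Lk(w_v,W_v)$. So the distance between a point of $\Sigma_\eta$ and a point of $\Sigma_{\eta'}$ in the join has cosine at most $\frac12\cos\pi+\frac12=0$, and is therefore at least $\pi/2$. The link in $Z$ is obtained from the join by adding the points $\zeta_\eta$, together with an arc of length $\pi/2$ from $\zeta_\eta$ to each point of $\Sigma_\eta$. A path from $\zeta_\eta$ to $\zeta_{\eta'}$ must traverse two of these arcs and pass through the join between two different sets $\Sigma$. This proves \eqref{angle}.

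\medskip
\noindent\emph{Step 4: curvature.}
Let $X^*$ be obtained from $X$ and the blocks $Z_1,\dots,Z_k$ by attaching, in each block, the graph $\Theta_{y_0}$ along $\bar\alpha$ and the disjoint graph $\Theta_{y_1}$ along $\bar\beta$. This is a finite connected piecewise Euclidean complex of dimension $\max(3,d)$. Put $G=\pi_1(X^*)$.

Near an interior point of an edge of $X$, the space $X^*$ consists of CAT(0) spaces glued along a geodesic segment, so it is locally CAT(0) there \cite[II.11.1]{BH99}. The only other points affected by the gluing are vertices $x$ of $X$, and it suffices to show that $\Lk(x,X^*)$ is CAT(1) \cite[II.5.2]{BH99}.

This link is a union of CAT(1) pieces. One piece is $\Lk(x,X)$. The others are the links, in the blocks, of the vertices of the graphs $\Theta_{y_0}$ and $\Theta_{y_1}$ that are sent to $x$. Each of the latter pieces is attached by a map from its set of points $\zeta_\eta$ to the vertices of $\Lk(x,X)$. This map is injective, because $\bar\alpha$ and $\bar\beta$ are locally injective. Since the pieces meet only in finitely many gluing points, their union is locally CAT(1). It remains to exclude isometrically embedded circles of length less than $2\pi$ \cite[II.5.4]{BH99}.

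Such a circle cannot lie in a single piece. It is therefore divided into at least two arcs, each lying in one piece and joining two distinct gluing points. At least one arc lies in a piece coming from a block, and has length at least $3\pi/2$ by \eqref{angle}. Any other arc has length at least $\pi/2$, either by \eqref{angle} or because distinct vertices in a link of a cube complex are at distance at least $\pi/2$. So the circle has length at least $2\pi$. Hence $X^*$ is nonpositively curved.

\medskip
\noindent\emph{Step 5: the fundamental group.}
Consider one block. The group $B_v=\pi_1(W_v)$ is the free product of copies $\Gamma_\eta$ of $\Gamma$, one for each $\eta$ starting at $v$. Take a further copy $\Gamma_v$ of $\Gamma$ for each vertex $v$. For $g\in\Gamma$, write $g_\eta\in\Gamma_\eta$ and $g_v\in\Gamma_v$ for its copies. Fix a maximal tree in $\Theta$, and let $x_\eta\in E$ be the element determined by $\eta$ and this tree.

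For a subgroup $J\leq\Gamma$, let $M(J)$ be the fundamental group of the graph of groups over $\Theta$ with vertex groups $B_v\times J_v$, edge groups $J$, and edge maps $g\mapsto g_\eta g_v$. Thus $M(J)$ is generated by $E$ and the vertex groups, subject to the relations
\begin{equation}\label{edge}
g_\eta\,g_v\,x_\eta=x_\eta\,g_{\bar\eta}\,g_{v'}\qquad(g\in J,\ \eta\text{ an edge from $v$ to $v'$}).
\end{equation}
Killing the vertex groups retracts $M(J)$ onto $E$. By construction, $M(K)$ is the fundamental group of $Z$ based at $(w_o,y_0)$, and $E$ is the subgroup carried by $\Theta_{y_0}$.

An element of $B_v\times K_v$ that lies in an edge group of $M(\Gamma)$ lies in the corresponding edge group of $M(K)$. So reduced words stay reduced, and we may regard $M(K)$ as a subgroup of $M(\Gamma)$. There is also a homomorphism $\rho:M(\Gamma)\to\Gamma$ that kills $E$ and every $B_v$ and sends $g_v$ to $g$. It satisfies $\rho(M(K))=K$.

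Let $x\in E$ be represented by the edge loop $\eta_1\cdots\eta_n$ at $o$. For $g\in\Gamma$, put
\begin{equation}\label{sigma}
\sigma_g(x)=\prod_{s=1}^n g_{\eta_s}^{-1}\,x_{\eta_s}\,g_{\bar\eta_s}.
\end{equation}
This element lies in $M(K)$ even when $g\notin K$. By \eqref{edge}, we have $g_\eta^{-1}x_\eta g_{\bar\eta}=g_vx_\eta g_{v'}^{-1}$ in $M(\Gamma)$. So the product telescopes, and
\begin{equation}\label{conj}
\sigma_g(x)=g_o\,x\,g_o^{-1}\quad\text{in }M(\Gamma).
\end{equation}
In particular, $\sigma_g:E\to M(K)$ is a well-defined injective homomorphism.

The homomorphism $\sigma_\gamma$ describes $\Theta_{y_1}$. To see this, let $\omega_v$ be the path $\{w_v\}\times\omega$ in $Z_v$. For an edge $\eta$ from $v$ to $v'$, let $\eta^0$ and $\eta^1$ be its copies in $\Theta_{y_0}$ and $\Theta_{y_1}$. The path $\delta_\eta\circ\omega$ is homotopic in $Z_v$ to the loop $\gamma_\eta$ followed by $\omega_v$. The rectangle $\omega\times[0,1]$ therefore gives a homotopy
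$$\omega_v\cdot\eta^1\cdot\omega_{v'}^{-1}\simeq\gamma_\eta^{-1}\cdot\eta^0\cdot\gamma_{\bar\eta}.$$
Hence the copy of $x$ in $\Theta_{y_1}$, joined to the base point by $\omega_o$, represents $\sigma_\gamma(x)$.

Now restore the index $i$. The path $\omega_o$ in $Z_i$ becomes a loop $\tau_i$ in $X^*$. By van Kampen's theorem, $G$ is generated by $\Lambda$, the groups $M_i(K)$ and the elements $\tau_i$, subject to the relations
\begin{equation}\label{pres}
x=\alpha_i(x),\qquad\tau_i^{-1}\sigma_\gamma(x)\tau_i=\beta_i(x)\qquad(x\in E_i).
\end{equation}
This is the fundamental group of a graph of groups in which $\Lambda$ is joined to each $M_i(K)$ by two edges. In particular, $\Lambda$ embeds in $G$.

\medskip
\noindent\emph{Step 6: finite quotients.}
Let $\pi$ be a homomorphism from $G$ to a finite group. Choose a finite-index normal subgroup $N$ of $\Gamma$ whose copies in all the groups $\Gamma_\eta$ lie in $\ker\pi$. By \eqref{dense}, there is $\kappa\in K$ with $\kappa\equiv\gamma$ modulo $N$. For $x\in E_i$, equations \eqref{sigma} and \eqref{conj} give
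$$\pi(\sigma_\gamma(x))=\pi(\sigma_\kappa(x))=\pi(\kappa_o\,x\,\kappa_o^{-1}),$$
where $\kappa_o\in M_i(K)$. Together with \eqref{pres}, this proves (a). It follows that $\Lambda\cap\ker\pi$ is balanced.

Conversely, let $N\leq\Lambda$ be balanced, and let $\pi_N:\Lambda\to\Sym(\Lambda/N)$ be the regular representation. Then $\pi_N\circ\alpha_i$ and $\pi_N\circ\beta_i$ are two free actions of the same finite quotient of $E_i$ on the same finite set. So there is a permutation $t_{i,N}$ with
$$t_{i,N}^{-1}\,\pi_N(\alpha_i(x))\,t_{i,N}=\pi_N(\beta_i(x))\qquad(x\in E_i).$$
Extend $\pi_N$ to $G$ by sending $\tau_i$ to $t_{i,N}$, and by mapping $M_i(K)$ via its retraction onto $E_i$ followed by $\pi_N\circ\alpha_i$. The retraction sends $\sigma_\gamma(x)$ to $x$, so the relations \eqref{pres} hold. The kernel of this extension meets $\Lambda$ in $N$. This proves (b), and with it the ``only if'' part of (c).

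\medskip
\noindent\emph{Step 7: an embedding.}
Assume from now on that the balanced subgroups have trivial intersection. The group
$$L=\Z\times\prod_{N\text{ balanced}}\Sym(\Lambda/N)$$
is residually finite. The maps $\pi_N$ embed $\Lambda$ in $L$, with first coordinate zero. Put $t_i=(1,(t_{i,N})_N)\in L$. Then $t_i\notin\Lambda$, and $t_i^{-1}\alpha_i(x)t_i=\beta_i(x)$ for all $x\in E_i$.

Let $G^+$ be obtained by amalgamating each $M_i(\Gamma)$ with $L$, identifying $x\in E_i$ with $\alpha_i(x)$. By \eqref{conj} and \eqref{pres}, the inclusions $\Lambda\leq L$ and $M_i(K)\leq M_i(\Gamma)$ extend to a homomorphism $G\to G^+$ with
$$\tau_i\mapsto\gamma_o\,t_i,$$
where $\gamma_o$ is taken in $M_i(\Gamma)$. We claim that it is injective.

Every element $g\in G$ has an expression
$$g=\lambda_0\,u_1\,\lambda_1\cdots u_n\,\lambda_n,\qquad u_s=\tau_{i_s}^{-\eps_s}\,m_s\,\tau_{i_s}^{\eps'_s},$$
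with $\lambda_s\in\Lambda$, $m_s\in M_{i_s}(K)$ and $\eps_s,\eps'_s\in\{0,1\}$. Choose one with $n$ minimal. Since $\Lambda$ embeds in $G^+$, we may assume that $n\geq1$. By \eqref{pres}, minimality has two consequences.
\begin{enumerate}
\item[\rm (R1)] If $\eps_s=\eps'_s=0$, then $m_s\notin E_{i_s}$. If $\eps_s=\eps'_s=1$, then $m_s\notin\sigma_\gamma(E_{i_s})$.
\item[\rm (R2)] Suppose that $i_s=i_{s+1}=i$. If $\eps'_s=\eps_{s+1}=0$, then $\lambda_s\notin\alpha_i(E_i)$. If $\eps'_s=\eps_{s+1}=1$, then $\lambda_s\notin\beta_i(E_i)$.
\end{enumerate}
The image of $g$ in $G^+$ is $\lambda_0^+m_1^+\lambda_1^+\cdots m_n^+\lambda_n^+$, where $\lambda_0^+,\lambda_n^+\in L$ and
$$m_s^+=\gamma_o^{-\eps_s}\,m_s\,\gamma_o^{\eps'_s}\in M_{i_s}(\Gamma),\qquad\lambda_s^+=t_{i_s}^{\eps'_s}\,\lambda_s\,t_{i_{s+1}}^{-\eps_{s+1}}\in L\quad(0<s<n).$$

We have $m_s^+\notin E_{i_s}$ for every $s$. When $\eps_s=\eps'_s$, this follows from (R1) and \eqref{conj}. Otherwise $\rho(m_s^+)$ lies in $K\gamma$ or $\gamma^{-1}K$, so it is nontrivial by \eqref{dense}, whereas $\rho$ kills $E_{i_s}$. Similarly, if $i_s=i_{s+1}=i$, then $\lambda_s^+\notin\alpha_i(E_i)$. When $\eps'_s=\eps_{s+1}$, this follows from (R2). Otherwise $\lambda_s^+$ does not even lie in $\Lambda$. So the image of $g$ is a reduced word in the amalgam $G^+$, and it is nontrivial. This proves the claim.

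\medskip
\noindent\emph{Step 8: $G^+$ is residually finite.}
We use a theorem of Boler and Evans \cite{BE73}: if $D$ is a retract of each of two residually finite groups, then their free product amalgamated along $D$ is residually finite. To apply it we split $G^+$ in a different way.

Let $v$ and $\eta$ now range over the vertices and oriented edges of all the graphs $\Theta_i$. For $\eta$ in $\Theta_i$, put $\ell_\eta=\alpha_i(x_\eta)\in L$. By \eqref{edge}, the group $G^+$ is generated by $L$ and the groups $V_v=B_v\times\Gamma_v$, subject to the relations
\begin{equation}\label{plus}
g_{\bar\eta}\,g_{v'}=\ell_\eta^{-1}(g_\eta\,g_v)\,\ell_\eta\qquad(g\in\Gamma,\ \eta\text{ an edge from $v$ to $v'$}).
\end{equation}
Each $V_v$ is residually finite. Let $D_v\leq V_v$ be generated by the elements $g_\eta g_v$, for $g\in\Gamma$ and $\eta$ starting at $v$. This subgroup is the graph of the homomorphism $B_v\to\Gamma_v$ given by $g_\eta\mapsto g_v$. So $D_v$ is a retract of $V_v$, and it is the free product of the subgroups $\{g_\eta g_v:g\in\Gamma\}$.

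Let $P$ be the free product of $L$ and one new copy $\Gamma_e$ of $\Gamma$ for each unoriented edge $e$. It is residually finite. For each $e$, choose an orientation $\eta$, and define embeddings $\iota_\eta,\iota_{\bar\eta}:\Gamma\to P$ by
$$\iota_\eta(g)=g_e,\qquad\iota_{\bar\eta}(g)=\ell_\eta^{-1}g_e\,\ell_\eta.$$
Let $P_v\leq P$ be generated by the groups $\iota_\eta(\Gamma)$, for all $\eta$ starting at $v$. Since no edge is a loop, these groups are conjugates of distinct factors $\Gamma_e$ by elements of $L$. Conjugating each $\Gamma_e$ by an element of $L$, while fixing $L$, defines an automorphism of $P$. Hence $P_v$ is the free product of the groups $\iota_\eta(\Gamma)$ and is a free factor of $P$. In particular it is a retract of $P$, and the assignment $g_\eta g_v\mapsto\iota_\eta(g)$ defines an isomorphism $D_v\to P_v$.

Amalgamate each $V_v$ with $P$ along this isomorphism. Eliminating the generators $g_e$ from the resulting presentation leaves exactly \eqref{plus}, so the result is $G^+$. Perform these finitely many amalgamations one at a time. As each $V_v$ retracts onto $D_v$, the group obtained at any stage retracts onto $P$, and hence onto the next amalgamated subgroup. So the theorem of Boler and Evans applies at every stage. Therefore $G^+$ is residually finite, and by Step 7 so is $G$. This completes the proof of (c).
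\end{proof}

\section{Proof of Proposition \ref{Slow}}

\begin{proof}
We encode a counter machine in a finitely presented ring $R$, in such a way that the run of the machine controls the additive order of one element. We then pass to a Steinberg group of $R$.

Our machine has finitely many states, and counters $c_0,c_1,\dots,c_d$ holding nonnegative integers. A \emph{command} moves the machine from a state $q$ to a state $q'$ and is of one of four kinds. An \emph{increment} adds one to some $c_i$. A \emph{decrement} applies only when $c_i>0$, and subtracts one from $c_i$. A \emph{zero test} applies only when $c_i=0$, and changes no counter. An \emph{idle} command changes no counter. Exactly one command applies to each configuration, and $c_0$ is only ever incremented. There is an initial state $q_0$, and there are two special states $q_*$ and $q_\dagger$. There is just one idle command, and it is the only command that starts at $q_*$.

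Counter machines can simulate all algorithms \cite{M67}. So we can fix a single machine that behaves as follows when started in state $q_0$, with $c_1$ equal to an index of an algorithm for $h$ and all other counters zero. For $m=1,2,3,\dots$ in turn, it
\begin{enumerate}
\item computes $h(m)$;
\item visits $q_*$ until its total number of visits to $q_*$ is $h(m)$;
\item raises $c_0$ to $m!$ and then visits $q_\dagger$ once.
\end{enumerate}
It makes no other visits to the special states.

The unital ring $R$ has a generator $q$ for each state, and further generators arranged in the blocks
$$\{x_0,x_0^{-1},p_0\},\quad\{x_1,p_1\},\quad\dots,\quad\{x_d,p_d\},\quad\{y_I:I\text{ a command}\}.$$
We impose that generators in different blocks commute, that $x_0^{-1}$ is a two-sided inverse of $x_0$, and that
\begin{equation}\label{kill}
q_\dagger\,p_0=0.
\end{equation}
For each command $I$ from $q$ to $q'$, we also impose one of the following relations:
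\begin{equation}\label{rules}
\begin{aligned}
q&=q'x_iy_I&&\text{if $I$ increments $c_i$},\\
qx_i&=q'y_I&&\text{if $I$ decrements $c_i$},\\
qp_i&=q'p_iy_I&&\text{if $I$ is a zero test of $c_i$},\\
2q&=q'y_I&&\text{if $I$ is the idle command}.
\end{aligned}
\end{equation}
The ring $R$ is finitely presented and does not depend on $h$.

A \emph{position} is a tuple $b=(c_0,\dots,c_d,w)$, where $w$ is a word in the letters $y_I$, called the history. Put
$$[b]=x_0^{c_0}p_0\;x_1^{c_1}p_1\cdots x_d^{c_d}p_d\;w\in R.$$
Let $(q^{(s)},b^{(s)})$ be the state and position at time $s$ of the run for $h$. Here the history starts out empty, and executing $I$ adds the letter $y_I$ on its left. Let $\nu(s)$ be the number of visits to $q_*$ strictly before time $s$, and put $r=q_0[b^{(0)}]$. By \eqref{rules} and induction on $s$,
\begin{equation}\label{run}
q^{(s)}[b^{(s)}]=2^{\nu(s)}r\quad\text{for all }s\geq0.
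\end{equation}

We first show that $2^{h(m)}r=0$ in every quotient ring of $R$ with at most $m$ elements. In such a ring the unit $x_0$ satisfies $x_0^{m!}=1$. Let $s$ be the time of the $m$th visit to $q_\dagger$. Then $\nu(s)=h(m)$ and $c_0=m!$. So the left side of \eqref{run} begins with $q_\dagger x_0^{m!}p_0=q_\dagger p_0$, and it vanishes by \eqref{kill}.

Next suppose that the run visits $q_*$ at least $n$ times, where $n\geq1$. We construct a finite $R$-module on which $r$ acts with additive order $2^n$. Let $s_*$ be the time of the $n$th visit. Choose $N$ larger than $s_*+1$ and larger than all counter values up to time $s_*+1$. Let $\mathcal B$ be the set of tuples $(c_0,\dots,c_d,w)$ with $c_0\in\Z/N\Z$, with $0\leq c_i\leq N$ for $i\geq1$, and with $|w|\leq N$. Let $U$ be the free $\Z/2^n\Z$-module on $\mathcal B$ and one further basis vector $\epsilon$.

On $\mathcal B$, let $x_i$ add one to $c_i$, and let $y_I$ add its letter on the left of $w$. In both cases the result is zero if it falls outside $\mathcal B$. Let $p_i$ fix the tuples with $c_i=0$ and kill the others. Let all these generators fix $\epsilon$. Then $x_0$ acts invertibly, and the commutation relations hold. A state $q$ acts by $q\epsilon=0$ and
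$$qb=\begin{cases}2^{\nu(s)}\epsilon&\text{if }(q,b)=(q^{(s)},b^{(s)})\text{ for some }s\leq s_*,\\0&\text{otherwise.}\end{cases}$$
Here $s$ is unique, since it is the length of the history. Relation \eqref{kill} holds because $0<c_0<N$ at each visit to $q_\dagger$ up to time $s_*$.

To check \eqref{rules}, write the relation for $I$ as $\mu\,q\,u=q'u'y_I$, where $\mu\in\{1,2\}$ and $u,u'\in\{1,x_i,p_i\}$. Both sides kill $\epsilon$. Let $b\in\mathcal B$, and suppose first that
\begin{equation}\label{onrun}
(q,ub)=(q^{(s)},b^{(s)})\quad\text{for some }s\leq s_*.
\end{equation}
Then $I$ is the command executed at time $s$, and $(q',u'y_Ib)=(q^{(s+1)},b^{(s+1)})$. If $s<s_*$, both sides send $b$ to $2^{\nu(s+1)}\epsilon$. If $s=s_*$, the left side sends $b$ to $2\cdot2^{n-1}\epsilon=0$, and the right side sends it to zero by definition.

Now suppose that \eqref{onrun} fails, so that the left side kills $b$. If the right side did not kill $b$, we would have $(q',u'y_Ib)=(q^{(s+1)},b^{(s+1)})$ for some $s<s_*$. The leftmost letter of the history would show that $I$ was executed at time $s$. So $q=q^{(s)}$, and some $b'\in\mathcal B$ would satisfy $ub'=b^{(s)}$ and $u'y_Ib'=b^{(s+1)}$. The operator $u'y_I$ is injective on the elements of $\mathcal B$ that it does not kill. Hence $b=b'$, and \eqref{onrun} would hold after all. Thus $U$ is an $R$-module. The element $r$ sends the tuple with zero counters and empty history to $\epsilon$, so it acts with additive order $2^n$.

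The same formulas define an $R$-module with coefficients in $\Z$ if we take $c_0\in\Z$ and place no upper bound on the other counters, on the history, or on $s$. This module shows that $r$ has infinite additive order in $R$, whether or not $h$ is bounded.

Let $Q=\St_4(R)$ be the Steinberg group. It has generators $e_{ij}(t)$, for distinct $i,j\in\{1,2,3,4\}$ and $t\in R$, and relations
\begin{align*}
e_{ij}(t)e_{ij}(t')&=e_{ij}(t+t'),\\
[e_{ij}(t),e_{jk}(t')]&=e_{ik}(tt')&&\text{for distinct }i,j,k,\\
[e_{ij}(t),e_{kl}(t')]&=1&&\text{for }j\neq k\text{ and }i\neq l.
\end{align*}
The second relation shows that $Q$ is perfect. Krsti\'c and McCool \cite[Theorem 3]{KM99} proved that $\St_n$ of a finitely presented ring is finitely presented for $n\geq4$, so $Q$ is finitely presented. Put $a=e_{12}(r)$. As $r$ is an explicit product of generators of $R$, the second relation lets us compute a word for $a$ in a fixed finite generating set of $Q$. The map from $Q$ to elementary matrices over $R$ shows that $a$ has infinite order.

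Let $\theta$ be a homomorphism from $Q$ onto a group of order at most $m$, and put $J_{ij}=\{t\in R:\theta(e_{ij}(t))=1\}$. These are additive subgroups of index at most $m$ in $R$. For distinct $i,j,k$ we have $J_{ij}R\subseteq J_{ik}$ and $RJ_{jk}\subseteq J_{ik}$. So all the $J_{ij}$ are equal to a single two-sided ideal. By what we showed above, this ideal contains $2^{h(m)}r$. This proves (i).

If $h$ is unbounded, then the finite module $U$ exists for every $n$. The group $Q$ acts on the finite set $U^4$ by elementary matrices, and $a$ acts with order $2^n$. This proves (ii).
\end{proof}

\section{Proof of Corollary \ref{Complete}}

\begin{proof}
A finitely presented group is residually finite exactly when every word either follows from the relations or is detected by a finite quotient. This is a $\Pi_2$ condition.

For hardness, recall that it is $\Pi_2$-complete to decide whether the $e$th computably enumerable set is infinite. Let $h_e(m)$ be the number of elements enumerated into this set during the first $m$ steps. Let $a_e\in Q$ be the element that Proposition \ref{Slow} assigns to $h_e$, and let $G_e$ be the group that Theorem \ref{Transfer} assigns to $\langle a_e\rangle$.

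The three-dimensional complex for $G_e$ can be computed from $e$. Indeed, $Q$, $E_1$ and $\phi$ are fixed, as are the data in Step 1 of the proof of Theorem \ref{Gluing}. Nielsen reduction gives a basis of $E_2$, written in terms of the relators of $Q$ and the word for $a_e$. This determines $\alpha_2$ and $\beta_2$ on that basis, and Steps 2--4 are explicit.

If $h_e$ is unbounded, then $G_e$ is residually finite by Proposition \ref{Slow}(ii) and Theorem \ref{Transfer}(c). If $h_e$ is bounded by $k$, then the nontrivial element $a_e^{2^k}$ is trivial in every finite quotient of $Q$, and $G_e$ is not residually finite by Theorem \ref{Transfer}(c). So $G_e$ is residually finite if and only if the $e$th computably enumerable set is infinite.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BT78} B. Baumslag and M. Tretkoff, \emph{Residually finite HNN extensions}, Comm. Algebra \textbf{6} (1978), 179--194.

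\bibitem{Be73} C. H. Bennett, \emph{Logical reversibility of computation}, IBM J. Res. Develop. \textbf{17} (1973), 525--532.

\bibitem{BE73} J. Boler and B. Evans, \emph{The free product of residually finite groups amalgamated along retracts is residually finite}, Proc. Amer. Math. Soc. \textbf{37} (1973), 50--52.

\bibitem{B10} K. Bou-Rabee, \emph{Quantifying residual finiteness}, J. Algebra \textbf{323} (2010), 729--737.

\bibitem{BM15} K. Bou-Rabee and D. B. McReynolds, \emph{Extremal behavior of divisibility functions}, Geom. Dedicata \textbf{175} (2015), 407--415.

\bibitem{BS16} K. Bou-Rabee and B. Seward, \emph{Arbitrarily large residual finiteness growth}, J. Reine Angew. Math. \textbf{710} (2016), 199--204.

\bibitem{Br24} H. Bradford, \emph{On the spectrum of residual finiteness growth functions}, arXiv preprint, 2024.

\bibitem{BH99} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Grundlehren Math. Wiss. 319, Springer, 1999.

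\bibitem{BW15} M. R. Bridson and H. Wilton, \emph{The triviality problem for profinite completions}, Invent. Math. \textbf{202} (2015), 839--874.

\bibitem{BuM00} M. Burger and S. Mozes, \emph{Lattices in product of trees}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{92} (2000), 151--194.

\bibitem{G87} M. Gromov, \emph{Hyperbolic groups}, Essays in group theory, Springer, 1987, 75--263.

\bibitem{KMS17} O. Kharlampovich, A. Myasnikov and M. Sapir, \emph{Algorithmically complex residually finite groups}, Bull. Math. Sci. \textbf{7} (2017), 309--352.

\bibitem{KM99} S. Krsti\'c and J. McCool, \emph{Presenting $\mathrm{GL}_n(k\langle T\rangle)$}, J. Pure Appl. Algebra \textbf{141} (1999), 175--183.

\bibitem{M67} M. L. Minsky, \emph{Computation: finite and infinite machines}, Prentice-Hall, 1967.

\bibitem{M95} S. Mozes, \emph{Actions of Cartan subgroups}, Israel J. Math. \textbf{90} (1995), 253--294.

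\bibitem{O26} OpenAI, \emph{A torsion-free hyperbolic group that is not residually finite}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{R82} E. Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. \textbf{14} (1982), 45--47.

\bibitem{W07} D. T. Wise, \emph{Complete square complexes}, Comment. Math. Helv. \textbf{82} (2007), 683--724.

\end{thebibliography}

\end{document}
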